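# The sharp area–genus inequality for embedded constant mean curvature surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meeks and Tinaglia proved that closed embedded surfaces of genus $g$ and constant mean curvature $H>0$ in a flat 3-torus have bounded area. We find the optimal bound asymptotically. In every flat 3-torus of volume $V$, the supremum of these areas is asymptotic to $\sqrt{8\pi gV/(H\log g)}$ as $g\to\infty$. We also find its asymptotics as $H\to0$. The upper bound holds for boundaries of domains in every closed oriented Riemannian 3-manifold. The same method improves the Choi–Wang area bound for minimal surfaces in positive Ricci curvature from $O(g)$ to $O(g/\log g)$.

## 1. Introduction

Mean curvature is the average of the principal curvatures. Surfaces may be disconnected, and the genus is then the sum of the genera of the components.

### Previous results

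Meeks and Tinaglia [MT1, Theorem 1.1] considered a flat 3-torus of diameter at most $d$ and injectivity radius at least $I_0$. They proved that a closed embedded surface of genus $g$ and constant mean curvature $H\in[a,b]\subset(0,\infty)$ has area at most a constant $A(g,a,b,d,I_0)$. Their proof is by contradiction and gives no rate in any variable. No such bound exists for $H=0$, by Traizet [T].

In the last remark of [MT1] they predicted an area bound for surfaces that bound a domain in any closed orientable 3-manifold, and described this as work in progress. I am not aware that a proof has appeared. Bourni, Sharp and Tinaglia [BST] proved an area bound for separating surfaces under a bound on the *Morse index* instead of the genus. Saturnino [S] proved one under an index bound when the ambient fundamental group is finite. For embedded minimal surfaces in positive Ricci curvature, the best bound I know is that of Choi and Wang [CW], which is linear in the genus.

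### New results

Let $N$ be a closed oriented Riemannian 3-manifold. Call $k$ *admissible* for $N$ if either

* $N$ is a flat torus and $k=0$, or
* $k>0$, $|\sec|\le k$, $\operatorname{inj}N\ge k^{-1/2}$, and $|\nabla^j\mathrm{Rm}|\le k^{1+j/2}$ for $1\le j\le5$.

Every $N$ has an admissible $k$.

**Theorem 1.** *For each $\varepsilon\in(0,1)$ there is a constant $C_0$, depending only on $\varepsilon$, with the following property. Let $k$ be admissible for $N$. Let $\Omega\subset N$ be a compact smooth domain of volume at most $V$, whose boundary $\Sigma$ has area $A$ and constant mean curvature $H>0$ for the inward normal. If $A\ge C_0(H+k/H)V$, then*
$$-\chi(\Sigma)\ \ge\ (1-\varepsilon)\,\frac{HA^2}{2\pi V}\,\log\frac{A}{HV}.$$

Since $-\chi(\Sigma)\le 2g$, solving for $A$ gives the following.

**Corollary 2.** *There is a universal constant $C$ such that every such boundary $\Sigma$, of genus $g$ and arbitrary area $A$, satisfies*
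$$A\le C\Big(H+\frac kH\Big)V+C\sqrt{\frac{gV}{H\log\big(2+g/(H^3V)\big)}}.$$

This proves the bound predicted in [MT1].

In a flat torus, every closed embedded surface of constant mean curvature $H>0$ bounds a domain into which its mean curvature vector points [MT1, Theorem 3.1]. So Corollary 2, with $k=0$, contains the main theorem of [MT1]. It replaces $d$ and $I_0$ by the volume alone. The next theorem shows that the logarithm and the constant $1/2\pi$ in Theorem 1 are optimal in every flat torus.

**Theorem 3.** *Fix a flat 3-torus of volume $V$. For $g\ge2$ and $H>0$, let $\mathcal A(g,H)$ be the supremum of the areas of its closed embedded surfaces of genus $g$ and constant mean curvature $H$. Put $\beta=(g-1)/(H^3V)$. Then*
$$\mathcal A(g,H)=(1+o(1))\sqrt{\frac{8\pi(g-1)V}{H\log\beta}}\qquad\text{as }\beta\to\infty.$$
*The same formula holds if only connected surfaces are allowed.*

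This covers both $g\to\infty$ with $H$ fixed and $H\to0$ with $g$ fixed.

**Theorem 4.** *Let $N$ be a closed 3-manifold with positive Ricci curvature. Every closed embedded minimal surface $\Sigma\subset N$ satisfies*
$$\operatorname{Area}(\Sigma)\le C(N)\,\frac{2+|\chi(\Sigma)|}{\log(2+|\chi(\Sigma)|)}.$$

I do not claim that Theorem 4 is sharp. The threshold $C_0$ in Theorem 1 comes from compactness arguments and is not explicit.

### Method and credit

Let $h$ be the thickness of $\Omega$, measured along inward normals. Where $\Sigma$ is nearly flat at the scale of $h$, we prove roughly that
$$\int 4H\varphi^2/h\le\int|\nabla\varphi|^2\qquad\text{and}\qquad\int h\le 2V.$$
We then remove the curved part of $\Sigma$ with a logarithmic cutoff $\varphi$, whose energy is controlled by $\chi(\Sigma)$ with the sharp constant.

That nearby disjoint sheets force a stability-type inequality is an idea of Colding and Minicozzi [CM]. Comparing area with the volume of a one-sided neighbourhood is used in [MT2]. Niu [N] recently combined a volume bound of this kind with Brendle's inequality for the inscribed radius, to study hypersurfaces of finite index. Section 3 uses a blow-up argument in the style of [An, CS] and the Fiala–Hartman inequality [F, Ha].

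Doubly periodic surfaces of genus two go back to Lawson [L] and Ritoré [R]. We need their precise thickness, so we construct them by gluing, using Kapouleas's doubling method (compare [BP]).

### Notation

In Sections 2–4, $k$ is admissible and $\Sigma=\partial\Omega$ has constant mean curvature $H\ge0$ for the inward normal $\nu$. We assume that
$$\Lambda:=(H^2+k)^{1/2}>0.$$
We write $\mathrm{II}$ for the second fundamental form, $K$ for the Gauss curvature, and $B(x,r)$ for intrinsic balls in $\Sigma$. By the Gauss equation,
$$K\le\Lambda^2,\qquad \tfrac12|\mathrm{II}|^2\le2\Lambda^2-K.$$
Define a scale-invariant measure and its total mass by
$$d\mu=(5\Lambda^2-K)\,dA,\qquad T=\mu(\Sigma)=5\Lambda^2A-2\pi\chi(\Sigma).$$
The density of $\mu$ is at least $\max\{\Lambda^2,|K|,\tfrac12|\mathrm{II}|^2\}$.

## 2. The thickness of the domain

Put $F(x,t)=\exp_x(t\nu(x))$ and
$$h(x)=\inf\{t>0:F(x,t)\in\Sigma\}\in(0,\infty].$$
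The function $h$ is lower semicontinuous and has a positive lower bound.

Fix $\sigma>0$ with $\Lambda\sigma\le1$, and fix $0<\delta\le\delta_0$, where $\delta_0$ is a small universal constant. Set
$$s=\delta\sigma,\qquad m=\min(h,s),\qquad W=\{|\mathrm{II}|<2/\sigma\}.$$
By the Riccati equation, $F$ is a local diffeomorphism on $W\times[0,2s]$. The pulled-back metric has the form $dt^2+g_t$, and $\|\operatorname{Hess}t\|\le3/\sigma$ in operator norm. In particular,
$$\big|\partial_t\log|v|_{g_t}\big|\le3/\sigma\qquad\text{for nonzero }v\in TW.\tag{1}$$
We have $\Delta t=-2H$ at $t=0$, and $\partial_t\Delta t=-|\operatorname{Hess}t|^2-\operatorname{Ric}(\partial_t,\partial_t)$. So if $\operatorname{Ric}\ge\lambda$, then
$$\Delta t\le-2H-\lambda t.\tag{2}$$

**Lemma 5.** *Suppose that $\operatorname{Ric}\ge\lambda$ and $2H+\lambda s\ge0$. Every Lipschitz function $\varphi$ with compact support in $W$ satisfies*
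$$\int_\Sigma(4H+\lambda m)\Big(\frac1m-\frac1s\Big)\varphi^2\le\frac{e^{12\delta}}{1-3\delta}\int_\Sigma|\nabla\varphi|^2.$$

No curvature bound is assumed at the far end of the normal segments.

*Proof.* By approximation we may assume that $\varphi$ is smooth. Extend it to be independent of $t$, and put $f(t)=(1/t-1/s)_+$.

The set $S=F^{-1}(\Sigma)\cap(W\times(0,2s))$ is a properly embedded surface that stays away from $t=0$. Let $\nu'$ be its unit normal pointing into $F^{-1}(\Omega)$. Put $c=-\langle\nu',\partial_t\rangle$, so that $|\nabla^St|^2=1-c^2$. Let $\mathrm{pr}:S\to W$ be the projection, and let
$$P=\{(x,h(x)):h(x)<s\}$$
be the set of lowest points of $S$ below height $s$. Vertical segments reach $P$ from inside $F^{-1}(\Omega)$, so $0\le c\le1$ on $P$. Consider the compactly supported Lipschitz vector field
$$Y=\varphi^2f(t)\nabla^St\quad\text{on }S.$$

We first assume that $\mathrm{pr}$ is generic near $S\cap(\operatorname{supp}\varphi\times[0,s])$. This means that its singularities are folds and cusps, with images in general position. Its critical values there form a finite union $\mathcal C$ of arcs. Above all but finitely many points of $\mathcal C$ lies exactly one singular point, which is a fold. Near $\operatorname{supp}Y$, the set $P$ is then a piecewise smooth domain in $S$.

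*Step 1: $\int_P\operatorname{div}_SY\ge0$.* By the divergence theorem, it suffices to examine the outward flux through the edges of $P$ above an arc $x(\theta)$ of $\mathcal C$. If the lowest point above $x(\theta)$ is regular, there is no edge.

Otherwise the lowest point is a fold, at height $t_1(\theta)$. On one side of the arc, $P$ is the lower sheet of this fold. The tangent plane at the fold is spanned by $x'$ and $\partial_t$, and $\partial_t$ points out of the lower sheet. The flux through this edge is therefore
$$\varphi^2f(t_1)\,|x'|_{g_{t_1}}\,d\theta.$$

On the other side, either there is no contribution, or $P$ lies in a regular sheet with an edge $\gamma(\theta)=(x(\theta),t_2(\theta))$, where $t_2>t_1$. A unit conormal $\eta$ is perpendicular to $\gamma'$, so
$$|\langle\partial_t,\eta\rangle|\,|\gamma'|\le|\partial_t\wedge\gamma'|=|x'|_{g_{t_2}}.$$
The flux through this second edge is thus at least $-\varphi^2f(t_2)|x'|_{g_{t_2}}d\theta$.

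On $(0,s)$ we have $-f'/f\ge1/t\ge3/\sigma$. By (1), the function $f(t)|x'|_{g_t}$ is nonincreasing in $t$. The two fluxes therefore have nonnegative sum.

*Step 2: the pointwise estimate.* Since $\operatorname{Hess}t(\partial_t,\cdot)=0$, inequality (2) gives, on $P$,
$$\Delta_St=\Delta t-\operatorname{Hess}t(\nu',\nu')-2Hc\le-(4H+\lambda t)c+\frac3\sigma|\nabla^St|^2.$$
Here we used $2H+\lambda t\ge0$ and $c\le1$. Since $\nabla\varphi\perp\partial_t$, we also have
$$|\langle\nabla^S\varphi,\nabla^St\rangle|=c\,|\langle\nabla\varphi,\nu'\rangle|\le c\,|\nabla\varphi|_{g_t}|\nabla^St|.$$
Now use $f'=-t^{-2}$, $f\le1/t$ and $f/\sigma\le\delta/t^2$:
$$
\begin{aligned}
\operatorname{div}_SY+(4H+\lambda t)f\varphi^2c
&\le-(1-3\delta)\varphi^2\frac{|\nabla^St|^2}{t^2}+2c|\varphi||\nabla\varphi|_{g_t}\frac{|\nabla^St|}{t}\\
&\le\frac{c\,|\nabla\varphi|^2_{g_t}}{1-3\delta}.
\end{aligned}
$$
Integrate over $P$ and apply Step 1. Under $\mathrm{pr}$, the measure $c\,dA_S$ becomes the area element of $g_{h(x)}$. By (1), this is at least $e^{-6\delta}dA$. Diagonalizing $g_t$ with respect to $g_0$, (1) also gives $|\nabla\varphi|_{g_t}^2dA_{g_t}\le e^{6\delta}|\nabla\varphi|^2dA$ for $t\le s$. This proves the lemma in the generic case.

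*Step 3: removing genericity.* Generic maps between surfaces are dense, by Whitney's theorem [GG, Chapter VI]. Perturb the $W$-component of the embedding of $S$. This gives generic surfaces $S_i$ that are images of $S$ under diffeomorphisms tending smoothly to the identity, with support in a fixed compact set.

Each $S_i$ bounds the corresponding image of $F^{-1}(\Omega)$ and has mean curvature $H+o(1)$. So Steps 1 and 2 apply to it, with an error $o(1)$. The truncated lowest heights $m_i$ converge to $m$ at every regular value of $\mathrm{pr}$, hence almost everywhere by Sard's theorem. Fatou's lemma finishes the proof. ∎

**Lemma 6.** *Let $U\subset\Sigma$ be measurable. Suppose that $|\mathrm{II}|\le1/\sigma$ on $B(x,\sigma)$ for every $x\in U$. Then*
$$\int_Um\le2e^{6\delta}\operatorname{Vol}(\Omega).$$

*Proof.* The map $F$ sends $\{(x,t):x\in U,\ 0<t<m(x)\}$ into $\Omega$, with Jacobian at least $e^{-6\delta}$. It suffices to show that it is at most two-to-one there when $\delta_0$ is small.

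Suppose instead that there are examples with $\delta\to0$ in which a point $p$ has three preimages. Rescale so that $s=1$. Then $\sigma\to\infty$ and $k\le\sigma^{-2}$. Pull everything back by $\exp_p$ to the ball of radius $\sigma$ in $T_pN$. The metrics converge to the Euclidean metric on compact sets.

The three normal segments lift to radial segments of length less than $1$, from distinct points $x_1,x_2,x_3$ to $0$. The $i$-th segment meets the lifted surface only at $x_i$, and does so orthogonally.

Along a subsequence, the sheets through the $x_i$ converge in $C^2_{\rm loc}$ to complete planes. The lifted surface is embedded, so these planes are parallel. Two of them, say the first two, have the same limiting inward normal, which we call upward. Let $D_1,D_2$ be the corresponding graphs over the horizontal disc of radius $2$. They are disjoint or equal. The origin lies strictly above both, because the $i$-th segment leaves $D_i$ upward and does not return.

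If $D_1$ and $D_2$ are disjoint, the segment from the lower graph to $0$ crosses the upper graph. This is impossible. If they are equal, then $x_1$ and $x_2$ are distinct critical points of $|x|^2$ on one graph, by the Gauss lemma. This is also impossible, since $|x|^2$ is strictly convex in graph coordinates when $\delta$ is small. ∎

## 3. A cutoff function with sharp energy

**Lemma 7.** *For each $Q>0$ there is $C_Q\ge1$ with the following property. If $\Lambda r\le1$ and $|\mathrm{II}|(x)\ge C_Q/r$, then*

1. *$\mu(B(x,r))\ge1/C_Q$, and*
2. *either $\mu(B(x,r))\ge Q$, or $B(x,r)$ contains a simple geodesic loop.*

*Proof.* Suppose that $(N_n,\Sigma_n,x_n,r_n)$ is a counterexample with $C_Q=n$. Choose $y_n$ maximizing $|\mathrm{II}|(y)\,(r_n-\operatorname{dist}(x_n,y))$ on the closed ball, and rescale so that $|\mathrm{II}|(y_n)=1$. Then
$$R_n:=r_n-\operatorname{dist}(x_n,y_n)\ge n,\qquad\Lambda_n\le1/n,\qquad|\mathrm{II}|\le2\ \text{ on }B(y_n,R_n/2).$$
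Work in normal coordinates at $y_n$, or in the universal cover if $N_n$ is a flat torus. Parametrize $\Sigma_n$ by its own exponential map at $y_n$, which is an immersion up to radius $\pi/\Lambda_n$. By elliptic estimates, a subsequence converges in $C^2_{\rm loc}$ to a complete minimal immersion $X:\mathbb R^2\to\mathbb R^3$ with $|\mathrm{II}|(0)=1$.

Let $D_n$ be the lifted sheet through $y_n$, written as a graph over a small fixed disc. We claim that, along a subsequence, a fixed smaller disc in $D_n$ injects into $N_n$. If $k_n>0$, this follows from $\operatorname{inj}N_n\to\infty$.

In flat tori, failure of the claim would give nonzero lattice vectors $v_n\to0$ joining points of $D_n$ that tend to the origin. The lifted surface is embedded and invariant under $v_n$. So translation by $v_n$ maps the middle half of $D_n$ into $D_n$. The limit graph is then tangent to a fixed direction near the origin. A minimal surface with this property is flat, a contradiction. This proves the claim.

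It follows that $\mu(B(x_n,r_n))$ is bounded below by a positive constant. Hence assertion 1 holds for large $n$, and assertion 2 must fail.

If $\operatorname{inj}_{\Sigma_n}(y_n)<\min(R_n,\pi/\Lambda_n)$, Klingenberg's lemma gives a simple geodesic loop in $B(y_n,R_n)$. Therefore $\operatorname{inj}_{\Sigma_n}(y_n)\to\infty$. Consequently $X$ has total absolute curvature at most $Q$, and it has no transverse self-intersections.

Two minimal discs through a point either coincide near it or meet transversally at nearby points. So any two sheets of $X$ through a point coincide locally. A complete minimal immersion of finite total curvature is proper [JM]. Hence $X$ is a finite covering of an embedded surface. The covering is trivial, because the fundamental group of an open surface is torsion-free.

Thus $X$ is a complete embedded minimal surface with finite total curvature and one end. Such a surface is a plane: it has density one at infinity [JM], and the monotonicity formula applies. This contradicts $|\mathrm{II}|(0)=1$. ∎

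**Lemma 8.** *For each $\varepsilon\in(0,1/4]$ there is $C_1=C_1(\varepsilon)$ with the following property. Put $R=(\varepsilon A/T)^{1/2}$, and suppose that $R>C_1\sigma>0$. Then there is a Lipschitz function $\varphi:\Sigma\to[0,1]$ such that $|\mathrm{II}|\le1/\sigma$ on the $\sigma$-neighbourhood of $\operatorname{supp}\varphi$, and*
$$\operatorname{Area}\{\varphi<1\}\le\varepsilon A,\qquad\int_\Sigma|\nabla\varphi|^2\le\frac{(1+2\varepsilon)T}{\log\big(R/(C_1\sigma)\big)}.$$

*Proof.* Set
$$Q=4\pi/\varepsilon,\qquad r=C_Q\sigma,\qquad C_1=4\pi C_Q^2/\varepsilon,\qquad r_1=C_1\sigma.$$
Then $3r<r_1<R\le1/\Lambda$, where the last inequality follows from $T\ge\Lambda^2A$.

Let $Z$ be a maximal subset of $\{|\mathrm{II}|\ge1/\sigma\}$ whose points have mutual distances at least $2r$. If $Z$ is empty, take $\varphi=1$. Otherwise let $d$ be the intrinsic distance to $Z$, with $d=\infty$ on components that miss $Z$. Then $|\mathrm{II}|<1/\sigma$ on $\{d\ge2r\}$. The balls $B(z,r)$, $z\in Z$, are disjoint, so Lemma 7 gives $\#Z\le C_QT$.

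Let $Z_t=\{d<t\}$, and let $\ell(t)$ be the length of $\{d=t\}$. We use the Fiala–Hartman inequality: for almost every $t<R$,
$$\ell(t)\le\int_0^t\Big(2\pi\chi(Z_u)-\int_{Z_u}K\Big)\,du.\tag{3}$$

We recall its proof in this situation. There are no conjugate points within distance $R$. So on $\{0<d\le R\}$, the function $d$ is locally the minimum of finitely many smooth functions with distinct unit gradients. Points where three of them agree are isolated. By Sard's theorem, the values of $d$ at points where two active gradients are opposite form a null set.

For $t$ outside a closed null set, $\partial Z_t$ is therefore piecewise smooth and varies smoothly with $t$. Its exterior angles are $-\theta_i$, with $\theta_i\in(0,\pi)$. The first variation of length and Gauss–Bonnet give
$$\ell'(t)=\int_{\partial Z_t}k_g-\sum_i2\tan\frac{\theta_i}2\le\int_{\partial Z_t}k_g-\sum_i\theta_i=2\pi\chi(Z_t)-\int_{Z_t}K.$$
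In polar coordinates about $Z$, $\ell(t)$ is almost everywhere the integral of a smooth positive Jacobian over a set of directions that shrinks as $t$ grows. Hence the singular part of its distributional derivative is nonpositive. This proves (3).

We now estimate the integrand in (3). For every $t$,
$$-\int_{Z_t}K\le\int_\Sigma(\Lambda^2-K)=T-4\Lambda^2A.$$
For $t<r$ we use $\chi(Z_t)\le2\#Z\le2C_QT$.

For $t\ge r$, let $D$ be a component of $Z_t$ with $\chi(D)>0$. It is a disc or a sphere, and it contains some ball $B(z,r)$ with $z\in Z$. By Lemma 7, either $\mu(D)\ge Q$ or $D$ contains a simple geodesic loop. In the second case the loop bounds a disc in $D$ on which $\int K\ge\pi$, so $\Lambda^2\operatorname{Area}(D)\ge\pi$. Therefore
$$2\pi\chi(Z_t)\le4\pi\Big(\frac TQ+\frac{\Lambda^2A}\pi\Big)=\varepsilon T+4\Lambda^2A.$$

Since $4\pi C_Qr=\varepsilon r_1$, inequality (3) yields
$$\ell(t)\le T\big((1+\varepsilon)t+\varepsilon r_1\big)\qquad\text{for almost every }t<R.$$
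Let $\varphi$ be the function $\log(d/r_1)/\log(R/r_1)$, truncated to $[0,1]$. The $\sigma$-neighbourhood of its support lies in $\{d\ge2r\}$. By the coarea formula,
$$\operatorname{Area}\{\varphi<1\}=\int_0^R\ell\le TR^2=\varepsilon A.$$
The energy bound follows from $\ell(t)\le(1+2\varepsilon)Tt$ on $[r_1,R]$. ∎

## 4. Proofs of Theorems 1 and 4

Fix $\varepsilon\le1/100$. Choose $\delta=\delta(\varepsilon)\le\delta_0$ with $e^{12\delta}/(1-3\delta)\le1+\varepsilon$, and set
$$s=\frac V{\varepsilon A},\qquad\sigma=\frac s\delta.$$
For a constant $C_2=C_2(\varepsilon)$, we have
$$J:=\Big(\frac R{C_1\sigma}\Big)^2=\frac{A^3}{C_2TV^2}.$$
Suppose that $\Lambda\sigma\le1$ and $J>1$. Take $\varphi$ from Lemma 8 and put $U=\{\varphi=1\}$. Lemmas 6 and 8 give
$$\operatorname{Area}(U)\ge(1-\varepsilon)A,\qquad\int_Um\le2(1+\varepsilon)V,\qquad E:=\int_\Sigma|\nabla\varphi|^2\le\frac{2(1+2\varepsilon)T}{\log J}.\tag{4}$$

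### Proof of Theorem 1

In this proof the constants implicit in $O(\varepsilon)$ are universal. The hypothesis reads $A\ge C_0\Lambda^2V/H$. For $C_0$ large in terms of $\varepsilon$, it implies $\Lambda\sigma\le1$ and $ks\le\varepsilon H$.

Assume first that $J>1$. Lemma 5, with $\lambda=-2k$, gives
$$\int_U\frac1m\le\frac As+\frac{(1+\varepsilon)E}{4(1-\varepsilon)H}.$$
By Cauchy–Schwarz and (4),
$$(1-\varepsilon)^2A^2\le\int_Um\int_U\frac1m\le2\varepsilon(1+\varepsilon)A^2+(1+O(\varepsilon))\frac{TV}{H\log J}.$$
Hence
$$HA^2\log J\le(1+O(\varepsilon))\,TV.\tag{5}$$
This inequality also holds, trivially, when $J\le1$.

Put $y=A/(HV)$ and $\Theta=T/(H^3V)$. Then $y\ge C_0\Lambda^2/H^2\ge C_0$, and (5) becomes
$$y^2\log\frac{y^3}{C_2\Theta}\le(1+O(\varepsilon))\,\Theta.$$
If $\Theta\le y^2\log y$, the logarithm on the left is at least $\log y-\log(C_2\log y)$. For large $C_0$ this is at least $(1-\varepsilon)\log y$. So in every case
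$$\Theta\ge(1-O(\varepsilon))\,y^2\log y.$$
Finally, $5\Lambda^2A/(H^3V)\le5y^2/C_0\le\varepsilon y^2\log y$. Subtracting this from $\Theta$ gives
$$\frac{-2\pi\chi(\Sigma)}{H^3V}\ge(1-O(\varepsilon))\,y^2\log y.$$
After renaming $\varepsilon$, this is the theorem. ∎

### Proof of Theorem 4

Pass to the universal cover, which has finite degree. There $\Sigma$ bounds a domain. Let $V=\operatorname{Vol}(N)$, choose $\lambda>0$ with $\operatorname{Ric}\ge\lambda$, and take $\varepsilon=1/100$. We may assume that $A$ is large in terms of $N$, so that $\Lambda\sigma\le1$.

If $T\le A^2$, then $J\ge A/(C_2V^2)>1$. Lemma 5 with $H=0$, together with (4), gives
$$\frac{\lambda A}2\le\lambda\int_U\Big(1-\frac ms\Big)\le(1+\varepsilon)E\le\frac{3T}{\log J}.$$
Thus $T\ge c(N)A\log A$ with $c(N)>0$. This is also true if $T>A^2$. Since $T=5kA-2\pi\chi(\Sigma)$, we obtain $A\log A\le C(N)|\chi(\Sigma)|$ for large $A$. The theorem follows. ∎

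## 5. Thin surfaces of genus two

**Proposition 9.** *For each $r_0>0$ there are $\tau_0,C>0$ with the following property. Let $\Gamma\subset\mathbb C$ be a lattice of covolume $1$ with no nonzero vector shorter than $4r_0$, and let $0<\tau<\tau_0$. Then $(\mathbb C/\Gamma)\times\mathbb R$ contains a closed connected embedded surface of genus $2$ and constant mean curvature $\pi\tau$. It has area at least $2-C\tau^2$ and lies in the slab*
$$|z|\le\tau\big(\log(1/\tau)+C\big).$$

*Proof.* These lattices form a compact family, so the constants below depend only on $r_0$.

*Step 1: an approximate solution.* On $\mathbb T=\mathbb C/\Gamma$, let $G$ be the Green function, with $\Delta G=-2\pi$ away from $0$ and with $G-\log|w|$ smooth near $0$. It is even. Normalize it so that $G=\log|w|+O(|w|^2)$.

Let $\zeta(w)=\zeta_0(|w|/\sqrt\tau)$ be a cutoff equal to $1$ for $|w|\le\sqrt\tau$ and to $0$ for $|w|\ge2\sqrt\tau$. On $M^+=\mathbb T\setminus\{|w|<\tau/2\}$ define
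$$X(w)=\zeta\cdot\Big(w+\frac{\tau^2}{4\bar w},\ \tau\log\frac{2|w|}\tau\Big)+(1-\zeta)\cdot\Big(w,\ \tau G(w)+\tau\log\frac2\tau\Big).$$
With $w=\frac\tau2e^{\xi+i\theta}$, the first map is the catenoid $(\tau\cosh\xi\,e^{i\theta},\tau\xi)$. Reflection in $z=0$ therefore extends $X$ to a smooth embedding of the double $M$ of $M^+$, which has genus two. Let $\nu$ be its normal pointing into the bounded region. Call a function on $M$ *symmetric* if it is invariant under this reflection and under $w\mapsto-w$.

Fix a smooth even function $\rho$ on $\mathbb T\setminus\{0\}$ that equals $|w|$ for $|w|\le r_0$ and lies in $[r_0,2r_0]$ elsewhere. Put
$$\hat g=\rho^{-2}|dw|^2,\qquad\omega=\rho+\frac{\tau^2}{4\rho}\ge\tau,\qquad q=\frac{2\tau^2}{\omega^2},\qquad L=\log\frac{2r_0}\tau,$$
and extend $\hat g,\omega,q$ to $M$ by reflection. The metric $\hat g$ has uniformly bounded geometry. It contains the flat cylinder $[-L,L]\times S^1$, on which $q=2\operatorname{sech}^2\xi$. All norms below refer to $\hat g$, with a fixed Hölder exponent $\alpha\in(0,1)$.

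In each $C^j$ norm,
$$\omega^{-2}g_X=\hat g+O(\tau),\qquad\omega^2|\mathrm{II}_X|^2=q+O(\tau),\qquad\omega^2(H_X-\pi\tau)=O(\tau^2).\tag{6}$$
For $|w|\le\sqrt\tau$ this holds because the surface is a catenoid and $\omega^2=O(\tau)$. Elsewhere the horizontal coordinate is $w(1+O(\tau))$, and the surface is a graph with $|\nabla z|=O(\tau/\rho)$ and $|\nabla^2z|=O(\tau/\rho^2)$. This gives the first two estimates, and also
$$2H_X=-\Delta z+O(\tau^3/\rho^4).$$
On the transition annulus, $z$ differs from a harmonic function by $O(\tau^2)$, with scale-invariant derivative bounds. Outside it, $-\Delta z=2\pi\tau$. This proves (6).

Put $\mathcal L=\Delta_{\hat g}+q$. The linearization of twice the mean curvature is $\Delta_{g_X}+|\mathrm{II}_X|^2$. Near each point $p$, the rescaled surface $X/\omega(p)$ has bounded geometry, and $\omega\ge\tau$. So by (6), the mean curvature $H_u$ of $X+u\nu$ satisfies
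$$2\omega^2(H_u-\pi\tau)=\mathcal Lu+e+\mathcal R(u),\qquad\|e\|_{C^\alpha}\le C\tau^2,\qquad\mathcal R(0)=0,$$
where
$$\|\mathcal R(u)-\mathcal R(v)\|_{C^\alpha}\le C\Big(\tau+\frac{\|u\|_{C^{2,\alpha}}+\|v\|_{C^{2,\alpha}}}\tau\Big)\|u-v\|_{C^{2,\alpha}}\tag{7}$$
whenever $u/\tau$ and $v/\tau$ are small in $C^{2,\alpha}$. All terms preserve symmetry.

*Step 2: the linear estimate.* We claim that for small $\tau$ and symmetric $u$,
$$\|u\|_\infty\le CL^2\|\mathcal Lu\|_\infty.\tag{8}$$
Otherwise there is a sequence with $\tau\to0$, $\|u\|_\infty=1$ and $\|\mathcal Lu\|_\infty=o(L^{-2})$.

The circular mean $\bar u(\xi)$ on the cylinder satisfies $\bar u''+q\bar u=o(L^{-2})$ and $\bar u'(0)=0$. The homogeneous equation has solutions $1-\xi\tanh\xi$ and $\tanh\xi$. Variation of constants gives, uniformly on $[0,L]$,
$$\bar u(\xi)=\bar u(0)(1-\xi\tanh\xi)+o(1),\qquad\bar u'(L)=-(1+o(1))\,\bar u(0)+o(L^{-1}).$$
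The part of $M^+$ outside the cylinder has bounded area, and $q=O(\tau^2)$ there. Integrating $\Delta_{\hat g}u$ over it gives $\bar u'(L)=o(L^{-1})$. Hence $\bar u(0)=o(L^{-1})$, and $\bar u\to0$ uniformly.

Now take a subsequential limit based at points where $|u|=1$. It is a nonzero bounded function of one of two kinds.

* It may be harmonic on a punctured torus. Then it is constant, and so it is zero because its circular means vanish.
* It may solve $\Delta u+q_\infty u=0$ on $\mathbb R\times S^1$, where $q_\infty$ is $0$ or $2\operatorname{sech}^2\xi$. Its zeroth Fourier mode vanishes, and its odd modes vanish by symmetry. The other modes satisfy $u_j''=(j^2-q_\infty)u_j$ with $j^2-q_\infty\ge2$. Being bounded, they vanish too.

Both cases are contradictory, which proves (8). By self-adjointness and Schauder estimates, $\mathcal L:C^{2,\alpha}\to C^\alpha$ is invertible on symmetric functions, and its inverse has norm at most $CL^2$.

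*Step 3: the exact solution.* By (7), and since $\tau L^4\to0$, the map $u\mapsto-\mathcal L^{-1}(e+\mathcal R(u))$ is a contraction of a ball of radius $C\tau^2L^2$. Its fixed point gives a smooth surface of constant mean curvature $\pi\tau$, with $\|u\|_{C^{2,\alpha}}=o(\tau)$.

The surface $X(M)$ consists of a catenoidal piece of scale $\tau$ and two graphs of small slope and bounded curvature at heights $|z|\ge\tau$. It therefore has an embedded tubular neighbourhood of width comparable to $\tau$. So the new surface is embedded.

The height bound holds because $G$ is bounded above. Each half of the surface projects onto a set containing $\mathbb T\setminus\{|w|<2\tau\}$, which gives the area bound. ∎

## 6. Proof of Theorem 3

Put $n=g-1$ and
$$A_*=\sqrt{\frac{8\pi nV}{H\log\beta}}=HV\sqrt{\frac{8\pi\beta}{\log\beta}}.$$

**Upper bound.** By [MT1, Theorem 3.1], quoted in the introduction, Theorem 1 applies with $k=0$. Also $-\chi(\Sigma)\le2n$. So $y=A/(HV)$ satisfies either $y\le C_0(\varepsilon)$ or
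$$(1-\varepsilon)\,y^2\log y\le4\pi\beta.$$
As $\varepsilon$ is arbitrary, $y^2\le(8\pi+o(1))\beta/\log\beta$. That is, $A\le(1+o(1))A_*$.

**Lower bound.** We place a surface from Proposition 9 along a totally geodesic 2-torus of large area.

Let $e_1,e_2,e_3$ be a basis of the lattice defining $N$. For an integer $j\ge1$, put
$$v_1=je_1+e_2,\qquad v_2=je_2+e_3.$$
Let $\Gamma_j$ be the lattice they generate, $\Pi_j$ the plane they span, and $a_j$ the area of $\Pi_j/\Gamma_j$. Then $a_j\sim j^2|e_1\times e_2|$. Since $e_1,v_1,v_2$ is a basis of the lattice of $N$, the open slab
$$(\Pi_j/\Gamma_j)\times\Big(-\frac V{2a_j},\frac V{2a_j}\Big)\tag{9}$$
embeds isometrically in $N$.

Since $H\ge(\beta V)^{-1/3}$, we have $A_*\to\infty$ as $\beta\to\infty$. Fix $\kappa\in(0,1)$. Since $a_{j+1}/a_j\to1$, we can choose $j\to\infty$ so that
$$2a_j=(\kappa+o(1))A_*.$$

Let $p=\lfloor\sqrt n\rfloor$, and set
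$$\Gamma'=\Gamma_j+\mathbb Z\,\frac{pv_1+v_2}n.$$
This lattice contains $\Gamma_j$ with index $n$, so its covolume is $l^2$, where $l=(a_j/n)^{1/2}$. Its elements are the vectors $(i_1v_1+i_2v_2)/n$ with $i_1\equiv pi_2\pmod n$.

If $|i_1|,|i_2|<\sqrt n/2$, then $|i_1-pi_2|<n$, so $i_1=pi_2$. Since $p\ge\sqrt n/2$, this forces $i_1=i_2=0$. Moreover $v_1/j\to e_1$ and $v_2/j\to e_2$. Hence the nonzero vectors of the covolume-one lattice $\Gamma'/l$ have length bounded below in terms of $N$ alone.

Put $\tau=Hl/\pi$. Then $\tau^2=H^2a_j/(\pi^2n)$ is comparable to $(\beta\log\beta)^{-1/2}$. Thus
$$\tau\to0,\qquad\log(1/\tau)=\big(\tfrac14+o(1)\big)\log\beta.$$
Apply Proposition 9 to $\Gamma'/l$ and $\tau$. Dilate the surface by $l$, and lift it to the $n$-fold cover $(\Pi_j/\Gamma_j)\times\mathbb R$.

The result consists of two connected sheets joined by $n$ necks. It is connected and embedded, with genus $n+1=g$ and constant mean curvature $\pi\tau/l=H$. Its area is at least
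$$(2-o(1))\,a_j=(\kappa+o(1))A_*.$$
It lies in a symmetric slab of total width
$$2l\tau\big(\log(1/\tau)+C\big)=(1+o(1))\frac{Ha_j\log\beta}{2\pi n}=(\kappa^2+o(1))\frac V{a_j}.$$
Since $\kappa<1$, it fits inside (9) for large $\beta$, and so it embeds in $N$. Letting $\kappa\to1$ completes the proof. ∎
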